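\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{clm}{Claim}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\euler}{\mathrm{e}}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[]{Overlaying Minimization Diagrams is Almost Free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider minimization diagrams of semialgebraic functions of $d$ variables and of bounded description complexity. We show that the overlay of any number of such diagrams, with $n$ functions in total, has $O(n^{d+\eps})$ faces. This proves the overlay conjecture, previously known for $d\leq 3$. Moreover, the overlay can be cut into $O(n^{d+\eps})$ cells of bounded description complexity, and so can every arrangement of $n$ algebraic surfaces. The cells are obtained by derandomizing a random choice of one cell, for all points of $\RR^d$ at once. We also show that vertical decomposition, which was conjectured to achieve this bound for arrangements, can have $\Omega(n^{2d-4})$ cells.
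\end{abstract}

\maketitle

\section{Introduction}

Many geometric problems ask which of $n$ given functions is the smallest at a point $x\in\RR^d$. Voronoi diagrams and parametric optimization problems are typical examples. For a finite nonempty family $F$ of functions $f:\RR^d\to\RR\cup\{+\infty\}$, the \emph{label} of $x$ is the set
\[
\Min_F(x)=\{f\in F\colon f(x)\leq g(x)\text{ for all }g\in F\}.
\]
The \emph{minimization diagram} of $F$ groups the points by their labels. The \emph{overlay} of the diagrams of $F_1,\ldots,F_m$ groups them by all $m$ labels. Its \emph{faces} are the connected components of these groups.

Suppose that the functions are semialgebraic of bounded description complexity. Comparing all pairs of them gives about $n^2$ surfaces, and hence $O(n^{2d})$ faces. Halperin and Sharir~\cite{HS} for $d=2$, and Sharir~\cite{Sharir} for all $d$, proved that \emph{one} diagram has only $O(n^{d+\eps})$ faces, for every $\eps>0$. The exponent $d$ cannot be lowered. Applications often involve two diagrams at once, say, a lower and an upper envelope. This leads to the following question.
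\begin{itemize}
\item \emph{Can an overlay be substantially more complex than a single diagram can be?}
\end{itemize}
The \emph{overlay conjecture} says that it cannot: the bound $O(n^{d+\eps})$ should hold for overlays too. This was proved for $d=2$ by Agarwal, Schwarzkopf and Sharir~\cite{ASS}, and for $d=3$ by Koltun and Sharir~\cite{KS03}. For $d\geq 4$, the best bound for two diagrams that we know of is $O(n^{d+1+\eps})$~\cite{KS09}.

We prove the conjecture in all dimensions, and in a stronger form: we cut the faces into few \emph{simple} cells. The key tool comes from circuit complexity. Jukna~\cite{Jukna} derandomized circuits over the reals by showing that, if a random semialgebraic object is likely to be correct on each single input, then few such objects suffice for all inputs in $\RR^d$. Their number depends only \emph{logarithmically} on the description complexity of the objects. We apply this idea to random cells.

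A set is \emph{$t$-semialgebraic} if membership in it is determined by the signs of at most $t$ polynomials of degree at most $t$. A function is $t$-semialgebraic if the finite part of its graph is. A \emph{$c$-cell} is a connected $c$-semialgebraic set. We make no general position assumptions.

\subsubsection*{Decomposition of arrangements}
The simplest overlays are arrangements: the sign of a polynomial $p$ is the label for the family $\{p,0\}$. The \emph{decomposition problem} asks whether an arrangement of $n$ surfaces can be cut into roughly $n^d$ simple cells; see~\cite{AM,AMS}. The standard bound for $d\geq 4$ is $O(n^{2d-4+\eps})$~\cite{Koltun}.

\begin{thm}\label{thm:arr}
For all $d,t\geq 1$ and $\eps>0$ there is a constant $c$ with the following property. Given $n$ polynomials on $\RR^d$ of degree at most $t$ and a number $r\geq 1$, one can partition $\RR^d$ into at most $cr^{d+\eps}$ $c$-cells so that, on each cell, all but at most $n/r$ of the polynomials have constant sign.
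\end{thm}

For $r=2n$ we get $O(n^{d+\eps})$ cells on which all signs are constant.

\subsubsection*{Decomposition of overlays}
Our main result is that a diagram of $s$ functions costs about as much as $s$ surfaces do, although $\binom{s}{2}$ comparisons are involved in it.

\begin{thm}[Main result]\label{thm:main}
For all $d,t\geq 1$ and $\eps>0$ there is a constant $c$ with the following property. Let $F_1,\ldots,F_m$ be nonempty families of $t$-semialgebraic functions on $\RR^d$, with $|F_1|+\cdots+|F_m|=n$. Then $\RR^d$ can be partitioned into at most $cn^{d+\eps}$ $c$-cells, on each of which all $m$ labels are constant. In particular, the overlay has at most $cn^{d+\eps}$ faces.
\end{thm}

Note that $c$ does not depend on the number $m$ of diagrams. Partially defined functions are allowed: give them the value $+\infty$ outside their domains. If the constant function $+\infty$ is added to a family, the label also tells where no function is defined.

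One consequence is the same bound for the region between two envelopes in $\RR^{d+1}$ (Corollary~\ref{cor:sandwich}). Another is a search tree of size $O(n^{d+\eps})$ which finds a smallest function at a query point with $O(\log n)$ sign tests (Remark~\ref{rem:search}).

\subsubsection*{The vertical decomposition ``issue''}
Our cells are not those of the \emph{vertical decomposition} of Chazelle, Edelsbrunner, Guibas and Sharir~\cite{CEGS}, which we recall in Section~\ref{sec:vertical}. That decomposition has long been conjectured to have $O(n^{d+\eps})$ cells. We show that this is false for every $d\geq 5$.

\begin{thm}\label{thm:vertical}
For all $d\geq 3$ and $m\geq 1$ there are $n=2(d-2)m$ smooth cubic hypersurfaces in $\RR^d$ whose vertical decomposition has at least $m^{2d-4}$ cells.
\end{thm}

So, Koltun's upper bound $O(n^{2d-4+\eps})$ is tight, up to the $\eps$, for all $d\geq 4$.

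\begin{rem}[What is not proved]
The description complexity of our cells depends on $\eps$, and we give no bound on the time needed to find them. Theorem~\ref{thm:vertical} uses curved surfaces, and leaves the vertical decomposition of hyperplanes open.
\end{rem}

\subsubsection*{Organization}
Section~\ref{sec:related} discusses earlier work, and Section~\ref{sec:prelim} lists the known results we use. Section~\ref{sec:route} splits the argument into three steps, which are carried out in Sections~\ref{sec:step1}--\ref{sec:step3}. The three theorems are proved in Sections~\ref{sec:arr}--\ref{sec:vertical}.

\section{Related work}\label{sec:related}

The bounds of~\cite{HS,Sharir,ASS,KS03} on envelopes and overlays are proved by charging schemes. Koltun and Sharir~\cite{KS09} later embedded an overlay of $m$ diagrams into one diagram with $m-1$ additional variables. This gives $O(n^{d+m-1+\eps})$ faces for constant $m$. These arguments count faces, but do not cut them into simple cells. For the latter task, two approaches are known.

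\begin{itemize}
\item[(A)] Erect vertical walls, project, and recurse on the dimension.
\item[(B)] Cut the space by an auxiliary polynomial, and recurse in the parts.
\end{itemize}

Approach (A) gives slightly more than $n^{2d-3}$ cells for $d\geq 3$~\cite{CEGS}, and $O(n^{2d-4+\eps})$ cells for $d\geq 4$~\cite{Koltun}. Agarwal, Ezra and Sharir~\cite{AES24,AES26} obtained nearly tight bounds for substructures of arrangements in three and four dimensions, including minimization diagrams of trivariate functions. See~\cite{EHKS} for hyperplanes in high dimensions.

Approach (B) is due to Guth and Katz~\cite{GK} for points, and to Guth~\cite{Guth15} for varieties. Agarwal, Aronov, Ezra and Zahl~\cite{AAEZ} used it for point location among $n$ semialgebraic sets in $\RR^d$ with storage $O(n^{d+\eps})$. This is the work closest to ours. We have not seen Theorem~\ref{thm:arr} stated, but the reader should regard it as close to their result: one expects to get it by decomposing each leaf of their structure. Theorem~\ref{thm:main} does not follow in this way. Applied to the graphs of the functions, which lie in $\RR^{d+1}$, their method gives the exponent $d+1$.

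We also follow approach (B), with two additions. The first is a pigeonhole argument showing that the region of a typical function meets about as few parts as a hypersurface does. For $d=1$, such arguments are familiar from Davenport--Schinzel sequences with few blocks; see~\cite{Nivasch}. The second is a covering version of the ``infinite majority rule'' of~\cite{Jukna}, which combines Warren's bound on sign patterns with uniform convergence. With it, we only need to find one good part for each finite set of points. The use of linear programming duality before a net theorem is borrowed from Alon and Kleitman~\cite{AK}. The proof of Theorem~\ref{thm:vertical} is a separate, direct construction.

\section{Preliminaries}\label{sec:prelim}

Signs take values in $\{-1,0,+1\}$, and logarithms are binary. The \emph{description complexity} of a set is the least $t$ for which it is $t$-semialgebraic.

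\subsection{Quantifier elimination and cells}
The following is contained in~\cite[Chapters~14 and~16]{BPR}.

\begin{thm}\label{thm:qe}
For every $k$ there is a constant $C$ such that, for all $T\geq 2$, every coordinate projection and every connected component of a $T$-semialgebraic subset of $\RR^k$ is $T^C$-semialgebraic.
\end{thm}

In particular, there is a constant $b=b(d,t)$ with the following property. For any two $t$-semialgebraic functions $f,g$ on $\RR^d$, there are at most $b$ polynomials of degree at most $b$ whose signs at $x$ determine which of $f(x)<g(x)$, $f(x)=g(x)$ and $f(x)>g(x)$ holds. We call them the \emph{comparison polynomials} of the pair. The pair \emph{splits} a set if the outcome of this comparison is not the same at all points of the set.

We also need a decomposition of polynomial size, with an arbitrary exponent.

\begin{thm}[\cite{CEGS}]\label{thm:cegs}
For all $d$ and $T$ there is a constant $c$ such that, for any $s\geq 1$ polynomials on $\RR^d$ of degree at most $T$, the space can be partitioned into at most $cs^c$ $c$-cells on which all these polynomials have constant signs.
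\end{thm}

\subsection{Sign patterns and nets}
The \emph{growth function} $\Pi(q)$ of a Boolean matrix is the largest number of distinct rows in a submatrix formed by $q$ of its columns. Warren's theorem~\cite{Warren} has the following consequence.

\begin{thm}[{\cite[Lemma~1]{Jukna}}]\label{thm:growth}
Suppose that the rows of a Boolean matrix are points of $\RR^d$, and that each column is the indicator of a $T$-semialgebraic set. Then $\Pi(q)\leq(8\euler qT^2/d)^d$ for all $q\geq d$.
\end{thm}

The exponent is the dimension of the rows, however many parameters it takes to describe a column. We combine this with the one-sided form of the uniform convergence theorem.

\begin{thm}[\cite{HW,BEHW}]\label{thm:net}
Fix a probability distribution on the columns of a finite Boolean matrix. Suppose that, in every row, the $1$-entries have probability greater than $\beta>0$. If $q\geq 8/\beta$ columns are drawn independently, then the probability that some row has only zeros in these columns is at most $2\,\Pi(2q)\,2^{-\beta q/2}$.
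\end{thm}

\subsection{Polynomial partitions}
The \emph{parts} of a nonzero polynomial $P$ are the connected components of $\{x\in\RR^d\colon P(x)\neq 0\}$.

\begin{thm}\label{thm:partition}
For all $d$ and $b$ there is an integer $C_0\geq 1$ such that the following holds for every integer $D\geq 1$. For every absolutely continuous probability measure on $\RR^d$, there is a nonzero polynomial $P$ of degree at most $D$ such that:
\begin{enumerate}
\item[(i)] each part of $P$ has measure at most $C_0D^{-d}$;
\item[(ii)] $P$ has at most $C_0D^d$ parts;
\item[(iii)] the zero set of any nonzero polynomial of degree at most $b$ meets at most $C_0D^{d-1}$ parts.
\end{enumerate}
\end{thm}

Item (i) is the partitioning theorem of~\cite{GK}, in the form given in~\cite[Section~1]{Guth16}. Items (ii) and (iii) hold for every nonzero $P$ of degree at most $D$; see~\cite{Warren} and~\cite{BB,ST}, respectively.

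\section{The route to decomposition}\label{sec:route}

Fix nonempty families $F_1,\ldots,F_m$ of $t$-semialgebraic functions, with $n$ functions in total. The following parameters measure how far the labels are from being constant on a set $B\subseteq\RR^d$.

\begin{itemize}
\item A function $f\in F_j$ is \emph{active} in $B$ if $f\in\Min_{F_j}(x)$ for some $x\in B$.
\item The \emph{width} $w_j(B)$ is the number of distinct restrictions to $B$ of the functions of $F_j$ that are active in $B$. Choosing one active function for each such restriction gives a set of \emph{representatives} for $B$.
\item The \emph{weight} of $B$ is
\[
W(B)=\sum_{j=1}^m\varphi\big(w_j(B)\big),\qquad\text{where}\quad\varphi(s)=\min\left\{\tbinom{s}{2},\,Ms\right\}.
\]
Here $M$ is a positive integer, to be chosen later.
\end{itemize}

Thus, a small family pays for its pairs, while a large one pays only for its members. The weight is a nonnegative integer, and $W(\RR^d)\leq Mn$.

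\begin{clm}\label{clm:weight}
The weight has the following properties.
\begin{enumerate}
\item[(i)] If $A\subseteq B$, then $W(A)\leq W(B)$.
\item[(ii)] Every set $B$ has a finite subset of the same weight.
\item[(iii)] If $w_j(B)\leq 1$, then $\Min_{F_j}$ is constant on $B$. In particular, all labels are constant on a set of weight $0$.
\end{enumerate}
\end{clm}

\begin{proof}
Functions that are active in $A$ and distinct on $A$ are also active in $B$ and distinct on $B$. Since $\varphi$ is nondecreasing, this gives (i). For (ii), take one point witnessing the activity of each representative, and one point distinguishing each two representatives of the same family. For (iii), note that all active functions of $F_j$ coincide on $B$. At any $x\in B$ one of them is minimal, and hence all are. So the label of $x$ is the set of active functions.
\end{proof}

Our goal is to reduce the weight by a factor of about $D$ using about $D^d$ sets, where $D$ is a large constant. In the following outline, the hidden constants do not depend on $D$.

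\begin{description}
\item[Step 1] (Lemma~\ref{lem:pigeon}) If every pair of functions from one family splits at most $\kappa$ of some subsets of $B$, and $M$ is large, then the total weight of these subsets is at most $2\kappa W(B)$.
\item[Step 2] (Lemma~\ref{lem:heavy}) For every distribution on a finite set $X\subseteq B$, some set of description complexity $D^{O(1)}$ cuts out of $X$ a subset of probability $\Omega(D^{-d})$ and of weight $O(W(B)/D)$.
\item[Step 3] (Lemma~\ref{lem:cover}) Consequently, the entire set $B$ can be covered by $O(D^d\log D)$ semialgebraic sets, each meeting $B$ in a set of weight $O(W(B)/D)$.
\end{description}

The last step is the derandomization. By duality, Step~2 gives a random set which contains each single point with probability $\Omega(D^{-d})$. A union bound over the points would cost a factor of $\log|X|$, which is unbounded. Counting sign patterns replaces this factor by $\log D$.

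\section{Step 1: Small weights from few splittings}\label{sec:step1}

\begin{lem}\label{lem:pigeon}
Let $X_1,\ldots,X_N$ be subsets of $B$, not necessarily disjoint. Suppose that every pair of functions from the same family splits at most $\kappa$ of them, where $\kappa\geq 1$. If $M\geq N2^N$, then
\[
W(X_1)+\cdots+W(X_N)\leq 2\kappa\,W(B).
\]
\end{lem}

\begin{proof}
It is enough to treat one family. Let $R$ be its set of representatives for $B$, and let $s=|R|$. A function active in $X_i$ is active in $B$. So it agrees on $B$ with a member of $R$, which is then also active in $X_i$. We can therefore choose representatives $R_i\subseteq R$ for each $X_i$.

Two distinct functions $f,g\in R_i$ split $X_i$. Indeed, since both are active, we have $f\leq g$ at some point of $X_i$, and $g\leq f$ at some point of $X_i$. If the outcome of the comparison were constant, it would be equality. But $f$ and $g$ have different restrictions to $X_i$. Thus,
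\begin{equation}\label{eq:pairs}
\text{any two distinct functions lie together in at most $\kappa$ of the sets $R_i$.}
\end{equation}

If $\varphi(s)=\binom{s}{2}$, then \eqref{eq:pairs} yields
\[
\sum_i\varphi(|R_i|)\leq\sum_i\binom{|R_i|}{2}\leq\kappa\binom{s}{2}=\kappa\varphi(s).
\]

Otherwise $\varphi(s)=Ms<\binom{s}{2}$, and so $s>M$. Call the set $\{i\colon f\in R_i\}$ the \emph{type} of $f\in R$. By \eqref{eq:pairs}, no two functions can have the same type of size greater than $\kappa$. So at most $2^N$ functions have such large types, and
\[
\sum_i|R_i|\leq\kappa s+N2^N\leq\kappa s+M\leq 2\kappa s.
\]
Hence $\sum_i\varphi(|R_i|)\leq M\sum_i|R_i|\leq 2\kappa\varphi(s)$.
\end{proof}

The constant $M$ is huge, but it does not appear in the factor $2\kappa$. We will pay for it only once, in the initial weight $Mn$.

\section{Step 2: Heavy sets from polynomial partitions}\label{sec:step2}

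Let $C_0$ be the constant of Theorem~\ref{thm:partition} for $b=b(d,t)$. Given an integer $D\geq 2$, we set from now on
\begin{equation}\label{eq:M}
N=C_0D^d\qquad\text{and}\qquad M=N2^N.
\end{equation}

\begin{lem}\label{lem:heavy}
There is a constant $C=C(d,t)$ such that the following holds for every $D\geq 2$. For every set $B\subseteq\RR^d$, every finite $X\subseteq B$ and every probability distribution $\mu$ on $X$, there is a $D^C$-semialgebraic set $A$ with
\[
\mu(A\cap X)\geq\frac{1}{2N}\qquad\text{and}\qquad W(A\cap X)\leq\frac{C}{D}\,W(B).
\]
\end{lem}

\begin{proof}
Points of $X$ could lie on the zero set of a partitioning polynomial. To avoid this case, we blur them, using the standard trick of doubling each polynomial.

Choose $\eta>0$ smaller than all nonzero values $|p(x)|$, where $x\in X$ and $p$ is a comparison polynomial of a pair from one family. The polynomials $p-\eta$ and $p+\eta$ do not vanish on $X$, and their signs at $x\in X$ determine the sign of $p(x)$. Choose $\delta>0$ so that each of them has constant sign on the open ball of radius $\delta$ around each point of $X$. Let $\tilde\mu$ be the measure obtained by spreading each mass $\mu(x)$ uniformly over the ball around $x$.

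Apply Theorem~\ref{thm:partition} to $\tilde\mu$. We get at most $N$ parts $\tau_i$. Their measures sum to $1$, because the zero set of a nonzero polynomial has measure zero. Define
\[
A_i=\{x\in\RR^d\colon \|x-y\|<\delta\text{ for some }y\in\tau_i\}\qquad\text{and}\qquad X_i=A_i\cap X.
\]
Only balls around points of $X_i$ meet $\tau_i$, so $\mu(X_i)\geq\tilde\mu(\tau_i)$. By two applications of Theorem~\ref{thm:qe}, each $A_i$ has description complexity $D^{O(1)}$, with an exponent depending only on $d$.

Fix a pair of functions from one family. Suppose that none of its at most $2b$ polynomials $p\pm\eta$ has a zero in $\tau_i$. Since $\tau_i$ is connected, they have constant signs on $\tau_i$. By the choice of $\delta$, they have constant signs on $X_i$. Then so do the comparison polynomials themselves, and the pair does not split $X_i$. By Theorem~\ref{thm:partition}(iii), the pair therefore splits at most $\kappa=2bC_0D^{d-1}$ of the sets $X_i$. Lemma~\ref{lem:pigeon} gives $\sum_iW(X_i)\leq 2\kappa W(B)$.

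Call an index $i$ \emph{bad} if
\[
W(X_i)>8C_0\kappa D^{-d}\,W(B)=\frac{16bC_0^2}{D}\,W(B).
\]
At most $D^d/(4C_0)$ indices are bad. By Theorem~\ref{thm:partition}(i), their parts have total measure at most $1/4$. So some part $\tau_i$ whose index is not bad has measure at least $1/(2N)$. Take $A=A_i$.
\end{proof}

\section{Step 3: Covers from heavy sets}\label{sec:step3}

In this step, we need to know only one thing about the weight. Suppose that some subsets of a set $B\subseteq\RR^d$ are declared \emph{light}, in such a way that a set is light if and only if all its finite subsets are light. In particular, subsets of light sets are light.

\begin{lem}[Infinite covering rule]\label{lem:cover}
Let $T\geq 1$ be an integer, and $0<\gamma\leq 1$. Suppose that, for every finite $X\subseteq B$ and every probability distribution $\mu$ on $X$, there is a $T$-semialgebraic set $A$ such that $A\cap X$ is light and $\mu(A\cap X)\geq\gamma$. Then $B$ can be covered by
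\[
q=O\left(\frac{d}{\gamma}\log\frac{2T}{\gamma}\right)
\]
sets $A_1,\ldots,A_q$ such that every $A_i\cap B$ is light. Each $A_i$ has description complexity at most $T\binom{T+d}{d}$.
\end{lem}

\begin{proof}
First fix a nonempty finite set $X\subseteq B$. Form a Boolean matrix whose rows are the points of $X$. For every light subset of $X$ that can be cut out by a $T$-semialgebraic set, take one such set as a column. By the assumption and the minimax theorem, there is a distribution on the columns under which every $x\in X$ is covered with probability at least $\gamma$.

Draw $q$ columns independently. By Theorem~\ref{thm:growth}, and by Theorem~\ref{thm:net} with $\beta=\gamma/2$, they fail to cover $X$ with probability at most
\[
2\left(\frac{16\euler qT^2}{d}\right)^d2^{-\gamma q/4}.
\]
This is less than $1$ for $q=\lceil K(d/\gamma)\log(2T/\gamma)\rceil$, where $K$ is a sufficiently large absolute constant. So $X$ is covered by $T$-semialgebraic sets $A_1^X,\ldots,A_q^X$ such that every $A_i^X\cap X$ is light. The number $q$ does not depend on $X$.

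We now pass to the limit, assuming that $B\neq\emptyset$. On the collection of nonempty finite subsets of $B$, take an ultrafilter which contains $\{X\colon X\supseteq Y\}$ for every finite $Y\subseteq B$. It exists because these collections have the finite intersection property. ``Almost all $X$'' will refer to this ultrafilter. Put
\[
A_i=\{x\in\RR^d\colon x\in A_i^X\text{ for almost all }X\}.
\]
A point $x\in B$ belongs to almost all $X$. Since there are only $q$ indices, one index $i$ satisfies $x\in A_i^X$ for almost all $X$. So the sets $A_i$ cover $B$.

If $Y\subseteq A_i\cap B$ is finite, then $Y\subseteq A_i^X\cap X$ for almost all $X$, and so $Y$ is light. Hence $A_i\cap B$ is light. The bound on the description complexity of $A_i$ is Claim~\ref{clm:limit} in Appendix~\ref{app:limit}.
\end{proof}

\begin{cor}\label{cor:step}
There is a constant $C=C(d,t)$ such that, for every $D\geq 2$, the following holds with some integer $T'=T'(d,t,D)$. Every set $B\subseteq\RR^d$ can be covered by at most $CD^d\log D$ $T'$-semialgebraic sets $A$, each satisfying $W(A\cap B)\leq(C/D)\,W(B)$.
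\end{cor}

\begin{proof}
Call $Y\subseteq B$ light if its weight obeys the upper bound in Lemma~\ref{lem:heavy}. By Claim~\ref{clm:weight}(i) and (ii), a set is light exactly when all its finite subsets are. Apply Lemma~\ref{lem:cover} with $\gamma=1/(2C_0D^d)$ and $T=D^{O(1)}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:arr}}\label{sec:arr}

We iterate Corollary~\ref{cor:step}. The following lemma will serve for Theorem~\ref{thm:main} as well.

\begin{lem}\label{lem:iterate}
For all $d,t\geq 1$ and $\eps>0$ there are constants $M$ and $c$ with the following property. For any families of $t$-semialgebraic functions and any $r\geq 1$, one can partition $\RR^d$ into at most $cr^{d+\eps}$ $c$-cells, each of weight at most $W(\RR^d)/r$.
\end{lem}

\begin{proof}
Let $C$ be the constant of Corollary~\ref{cor:step}. Fix $D$ so large that $\rho=D/C$ and $q=\lceil CD^d\log D\rceil$ satisfy
\[
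\rho\geq 2\qquad\text{and}\qquad q\leq\rho^{d+\eps/2}.
\]
This fixes $T'$, and also $M$ by \eqref{eq:M}.

Build a tree of regions with root $\RR^d$. At a region $B$, take the cover $A_1,\ldots,A_q$ given by Corollary~\ref{cor:step}, padded with empty sets if necessary. The children of $B$ are the nonempty sets among
\[
(B\cap A_i)\setminus(A_1\cup\cdots\cup A_{i-1}),\qquad i=1,\ldots,q.
\]
They partition $B$, and each has weight at most $W(B)/\rho$. Stop at depth $L=\max\{1,\lceil\log_\rho r\rceil\}$. There are at most $q^L\leq(\rho r)^{d+\eps/2}$ leaves, each of weight at most $W(\RR^d)/r$.

Membership in a leaf is determined by the signs of at most $qT'L$ polynomials of degree at most $T'$, namely those used along the path to this leaf. Apply Theorem~\ref{thm:cegs} to these polynomials, and keep the cells that lie in the leaf. This partitions the leaf into $L^{O(1)}$ cells of bounded description complexity. Passing to subsets does not increase the weight. Since $L=O(1+\log r)$, the total number of cells is $O(r^{d+\eps})$.
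\end{proof}

Now let $p_1,\ldots,p_n$ be polynomials of degree at most $t$. We can discard those that are identically zero. Apply Lemma~\ref{lem:iterate} to the families $F_j=\{p_j,0\}$. Since $\varphi(2)=1$, we have $W(\RR^d)\leq n$. If the sign of $p_j$ is not constant on a cell, then neither is the label for $F_j$. By Claim~\ref{clm:weight}(iii), this family then contributes $1$ to the weight of the cell. So, on each cell, at most $n/r$ of the polynomials change their sign. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Apply Lemma~\ref{lem:iterate} with $r=2Mn$. Since $M$ is a constant, we get $O(n^{d+\eps})$ cells. As $W(\RR^d)\leq Mn$, each cell has weight at most $1/2$, and hence weight $0$. By Claim~\ref{clm:weight}(iii), all labels are constant on each cell. The cells are connected, so each lies in a single face of the overlay. Every face is therefore a union of cells, and there are at most as many faces as cells. \qed

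\begin{rem}[Point location]\label{rem:search}
For $r=2Mn$, the tree in the proof of Lemma~\ref{lem:iterate} has $O(n^{d+\eps})$ nodes and depth $O(\log n)$. The child containing a query point is determined by the signs of at most $qT'$ polynomials of degree at most $T'$. For a single family, store one minimal function at each leaf. Then a smallest function at any point is found with $O(\log n)$ sign tests of bounded degree.
\end{rem}

\subsection{The region between two envelopes}
Let $F$ and $G$ be nonempty families of real-valued $t$-semialgebraic functions on $\RR^d$, with $n$ functions in total. Their \emph{sandwich region} is
\[
S=\Big\{(x,z)\in\RR^{d+1}\colon\max_{g\in G}g(x)\leq z\leq\min_{f\in F}f(x)\Big\}.
\]
A face of $S$ is a maximal connected subset of $S$ whose points all lie on exactly the same graphs.

\begin{cor}\label{cor:sandwich}
The sandwich region can be partitioned into $O(n^{d+\eps})$ cells of bounded description complexity, each contained in one face. In particular, it has $O(n^{d+\eps})$ faces.
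\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to $F$ and $\{-g\colon g\in G\}$. Over a cell $\sigma$, the two envelopes are given by fixed functions $f$ and $g$. Partition the set $\{(x,z)\colon x\in\sigma,\ g(x)\leq z\leq f(x)\}$ according to which of the two inequalities are tight. By Theorems~\ref{thm:qe} and~\ref{thm:cegs}, the resulting sets can be cut into $O(1)$ cells of bounded description complexity.

A point $(x,z)\in S$ with $x\in\sigma$ lies on the graph of $f'\in F$ exactly when $z=f(x)$ and $f'\in\Min_F(x)$. The same holds for $G$. Both labels are constant on $\sigma$, so each of the new cells lies in one face.
\end{proof}

\section{Proof of Theorem~\ref{thm:vertical}}\label{sec:vertical}

\subsection{Vertical decomposition}
Each open cell of an arrangement is decomposed as follows; see~\cite{CEGS,Koltun}. The first coordinate $z$ is declared vertical. From a point of the cell, move down and up until the boundary is reached. The surfaces hit are the \emph{floor} and the \emph{ceiling} of the point. Vertical walls through the places where the floor or the ceiling changes cut the cell into \emph{prisms}. Each prism is projected along $z$ onto its \emph{base}. The base is decomposed recursively, with the next coordinate as the vertical one, and with the hypersurfaces bounding the base as the surfaces. Finally, the pieces of the base are lifted back to the prism.

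We need only one special case. Let $U$ be defined by finitely many inequalities $g(z,y)<0$. Suppose that each $g$ either does not depend on $z$, or is a strictly monotone function of $z$ onto $\RR$ for every $y$. Then ceilings come from increasing functions, and floors from decreasing ones. Choose one of each kind, with roots $z^+(y)$ and $z^-(y)$. The points having exactly this ceiling and this floor form the prism $z^-(y)<z<z^+(y)$, whose base is given by:
\begin{enumerate}
\item[(a)] $g(z^+(y),y)<0$ for all other increasing $g$;
\item[(b)] $g(z^-(y),y)<0$ for all other decreasing $g$;
\item[(c)] $z^-(y)<z^+(y)$, and all inequalities not involving $z$.
\end{enumerate}
If $U$ or a base is disconnected, its components are treated separately. This changes no floor or ceiling, and can only increase the number of pieces.

\subsection{The surfaces}
The idea is to let the successive ceilings read the digits of one coordinate $u$, while the floors read the digits of another coordinate $v$.

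Let $\omega(s)=2s^2/(1+s^2)$. For $j=1,\ldots,m$, put
\[
h_j(a)=\omega(2ma-2j+1)\qquad\text{and}\qquad I_j=\left(\tfrac{j-1}{m},\tfrac{j}{m}\right).
\]
The function $\omega$ is even and increases with $|s|$. Also, $\omega(0)=0$, $\omega(1)=1$ and $|\omega'|\leq 2$. Hence,
\begin{equation}\label{eq:h}
|h_j'|\leq 4m,\qquad h_j(I_j)=[0,1),\qquad h_j<h_p\text{ on }I_j\text{ for all }p\neq j.
\end{equation}

Let $k=d-2$ and $\Lambda=5m$. Name the coordinates $z_1,\ldots,z_k,u,v$, in the order in which they become vertical. Define affine functions by $\alpha_0=u$, $\beta_0=v$ and
\begin{equation}\label{eq:rec}
\alpha_i=z_i+\Lambda(\alpha_{i-1}-1),\qquad\beta_i=-z_i+\Lambda(\beta_{i-1}-1)\qquad(i=1,\ldots,k).
\end{equation}
Let $U$ be the open set defined by the $n=2km$ inequalities
\begin{equation}\label{eq:U}
\alpha_i-h_j(\alpha_{i-1})<0,\qquad\beta_i-h_j(\beta_{i-1})<0\qquad(1\leq i\leq k,\ 1\leq j\leq m).
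\end{equation}
We call $i$ the \emph{level} of such an inequality. Our surfaces are the zero sets of the left-hand sides. Clearing the positive denominator of $\omega$ shows that they are cubics. The set $U$ is a union of open cells of their arrangement.

By \eqref{eq:rec}, we have
\[
\alpha_i-h_j(\alpha_{i-1})=z_i-\Lambda+\big(\Lambda\alpha_{i-1}-h_j(\alpha_{i-1})\big).
\]
By \eqref{eq:h}, the bracket has derivative at least $m$ with respect to $\alpha_{i-1}$. So the $\alpha$-inequalities of level $i$ are increasing in each of $z_1,\ldots,z_i$, with derivative at least $1$. In the same way, the $\beta$-inequalities of level $i$ are decreasing in these variables, with derivative at most $-1$. In particular, all our surfaces are smooth.

\subsection{Counting the prisms}
Fix two sequences $j_1,\ldots,j_k$ and $j'_1,\ldots,j'_k$ in $\{1,\ldots,m\}$. Define functions $a_l$ of $u$ and $b_l$ of $v$ by
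\[
a_0=u,\qquad a_l=h_{j_l}(a_{l-1}),\qquad b_0=v,\qquad b_l=h_{j'_l}(b_{l-1}).
\]
At stage $l$, when $z_l$ is vertical, we will choose the ceiling coming from the $\alpha$-inequality $(l,j_l)$, and the floor coming from the $\beta$-inequality $(l,j'_l)$.

\begin{clm}\label{clm:base}
After $l$ stages, where $0\leq l\leq k$, the base is defined by:
\begin{enumerate}
\item[(i)] the inequalities \eqref{eq:U} of levels $i>l$, where the recursion \eqref{eq:rec} is now started from $\alpha_l=a_l$ and $\beta_l=b_l$;
\item[(ii)] some strict inequalities involving only $u$ and $v$, which hold whenever $a_{i-1}\in I_{j_i}$ and $b_{i-1}\in I_{j'_i}$ for all $1\leq i\leq l$.
\end{enumerate}
\end{clm}

\begin{proof}
For $l=0$ this is the definition of $U$. Assume the claim for $l-1$. As computed above, the remaining $\alpha$-inequalities are increasing in $z_l$, and the remaining $\beta$-inequalities are decreasing. The inequalities in (ii) do not involve $z_l$. So rules (a)--(c) apply.

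On the chosen ceiling we have $\alpha_l=a_l$, and on the chosen floor $\beta_l=b_l$. That is,
\[
z^+=a_l+\Lambda(1-a_{l-1})\qquad\text{and}\qquad z^-=-b_l-\Lambda(1-b_{l-1}).
\]
An $\alpha$-inequality of level greater than $l$ depends on $z_l$ only through $\alpha_l$. So rule (a) just replaces $\alpha_l$ by $a_l$ in it. Likewise, rule (b) replaces $\beta_l$ by $b_l$ in the $\beta$-inequalities. This gives (i).

The other inequalities of level $l$ become $h_{j_l}(a_{l-1})<h_p(a_{l-1})$ for $p\neq j_l$, and $h_{j'_l}(b_{l-1})<h_p(b_{l-1})$ for $p\neq j'_l$. These, and the inequality $z^-<z^+$, involve only $u$ and $v$. Suppose that $a_{l-1}\in I_{j_l}$ and $b_{l-1}\in I_{j'_l}$. Then the former hold by \eqref{eq:h}. Also, $a_l,b_l\geq 0$ and $a_{l-1},b_{l-1}<1$, so $z^-<0<z^+$. This gives (ii).
\end{proof}

After $k$ stages, only the conditions (ii) are left, and they can be satisfied. Indeed, pick any value $a_{k-1}\in I_{j_k}$. Since each $h_j$ maps $I_j$ onto $[0,1)$, we can successively pick preimages $a_{k-2}\in I_{j_{k-1}},\ldots,a_0\in I_{j_1}$. Take $u=a_0$, and find $v$ in the same way. So the last base is a nonempty open set, and it lifts through all stages to a nonempty open subset of $U$.

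Two different pairs of sequences choose different floors or different ceilings at the first stage where they differ. The lifted sets then lie in different prisms of this stage. Hence they meet no common cell of the vertical decomposition. There are $m^{2k}=m^{2d-4}$ pairs of sequences. \qed

\begin{rem}[General position]
The bound does not rely on degeneracies. Over a point of the last base, the lifted set is bounded. Its floors and ceilings are found by solving equations with nonzero derivatives, and the inequalities that select them are strict. So each of the finitely many sequences of floors and ceilings survives a sufficiently small perturbation of the surfaces.
\end{rem}

\appendix

\section{On limits of semialgebraic sets}\label{app:limit}

The following is an elementary, quantitative case of the definability of types over the reals; see~\cite{MS} for the general theory. Fix an ultrafilter on a set of indices $X$.

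\begin{clm}\label{clm:limit}
If all sets $A^X\subseteq\RR^d$ are $T$-semialgebraic, then the set
\[
A=\{x\colon x\in A^X\text{ for almost all }X\}
\]
has description complexity at most $T\binom{T+d}{d}$.
\end{clm}

\begin{proof}
Each $A^X$ is given by polynomials $p_1^X,\ldots,p_T^X$ of degree at most $T$ and by a set $\Sigma^X\subseteq\{-1,0,+1\}^T$ of allowed sign patterns. There are finitely many choices for $\Sigma^X$, so one set $\Sigma$ occurs for almost all $X$. Let $s_i(x)$ be the sign which $p_i^X(x)$ has for almost all $X$. Then $x\in A$ if and only if $(s_1(x),\ldots,s_T(x))\in\Sigma$. It is thus enough to show that each $s_i$ is determined by the signs of at most $K=\binom{T+d}{d}$ polynomials of degree at most $T$.

Write $p_i^X(x)=\ell^X(e(x))$, where $e(x)\in\RR^K$ is the vector of all monomials of degree at most $T$, and $\ell^X$ is a linear form. We show, by induction on the dimension of a subspace $V\subseteq\RR^K$, that the limit sign of $\ell^X(e)$ for $e\in V$ is determined by the signs of at most $\dim V$ linear forms.

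If $\ell^X$ vanishes on $V$ for almost all $X$, there is nothing to prove. Otherwise, rescale the nonzero restrictions $\ell^X|_V$ by positive factors to have norm $1$. By compactness of the sphere, they converge along the ultrafilter to a nonzero form $\ell$ on $V$. Where $\ell(e)\neq 0$, the limit sign is $\sgn\ell(e)$. On the kernel of $\ell$ in $V$, use the induction hypothesis. Taking $V=\RR^K$ completes the proof.
\end{proof}

\end{document}
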